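\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\Zd}{\mathbb{Z}^{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\title{Local limit theorem and fluctuations for the chemical distance in high dimensional critical percolation}
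\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove local limit theorems for the chemical distance, the number of pivotal edges and the effective resistance between two distant connected vertices in critical percolation on $\Zd$, $d>6$. For the first two quantities the error is an explicit power of the distance. The only hypothesis is that the two-point function is $O(|x|^{-\rho_0})$ for some $\rho_0>2d/3$.

The three quantities are known to be proportional to leading order. We find the order of the discrepancy in every dimension $d>6$. It is $|x|$ for $d>8$, with a nondegenerate conditionally Gaussian limit, $|x|\sqrt{\log|x|}$ for $d=8$, and $|x|^{4/3}$ for $d=7$. The proofs rest on a lace expansion which records distances, and in which compactness takes the place of a small parameter.
\end{abstract}

\section{Introduction}
A percolation cluster carries several natural notions of distance. One can count the edges of a shortest open path, count the edges that every open path must use, or measure electrical resistance. At criticality and above six dimensions, a long open connection should resemble a random walk path decorated with small loops. All three distances should then be proportional to the duration of the walk.

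Chatterjee, Chinmay, Hanson and Sosoe \cite[Theorem 1]{CCHS} confirmed this at the level of weak limits. They assume that $\Pp(0\lra x)\sim\mathbf c|x|^{2-d}$ and condition on $\{0\lra x\}$. They show that the three distances, divided by suitable multiples of $|x|^2$, converge jointly in law to $(T_d,T_d,T_d)$. Here $T_d$ is the lifetime of a Brownian motion conditioned to hit a unit vector, and has density
\begin{equation}\label{eq:fd}
f_d(t)=\frac{t^{-d/2}e^{-1/(2t)}}{2^{d/2-1}\Gamma(d/2-1)}\quad(t>0),\qquad f_d(t)=0\quad(t\le0).
\end{equation}
Blanc-Renaudie and Hutchcroft \cite{BRH} independently obtained the scaling limit of the whole cluster in all three metrics, and first observed that the joint limit is degenerate.

These results leave two questions open. Weak convergence does not control the probability that a distance takes a prescribed value, and a limit supported on the diagonal does not show how far apart the three metrics are. We answer the first question. For the second, we find the order of magnitude for all $d>6$ and the limit law for $d>8$.

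\subsection{Main Results}
We consider critical Bernoulli bond percolation on $\Zd$. The edges are the pairs $\{x,y\}$ with $0<\|x-y\|\le r_0$, where $r_0\ge1$ is an integer and the norm is $\ell^1$ or $\ell^\infty$. The \emph{nearest-neighbor} model is the case of the $\ell^1$ norm with $r_0=1$.

\begin{definition}
On $\{x\lra y\}$, let $P(x,y)$ be the number of pivotal edges for this event, $D(x,y)$ the chemical distance, and $R(x,y)$ the effective resistance when each open edge has resistance one. We write $S=(P,D,R)$, and $\Pp_x=\Pp(\,\cdot\mid0\lra x)$. Under $\Pp_x$, the arguments $(0,x)$ are omitted.
\end{definition}

Let $\tau(x)=\Pp(0\lra x)$. Our standing hypothesis is
\begin{equation}\label{H}\tag{H}
d>6,\qquad\tau(x)\le C|x|^{-\rho_0}\quad\text{for some }\rho_0>2d/3\text{ and all }x\neq0.
\end{equation}
It holds with $\rho_0=d-2$ for the nearest-neighbor model when $d\ge11$ \cite{Hara,FH}, and for sufficiently spread-out models when $d>6$ \cite{HHS}.

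\begin{theorem}\label{thm:llt}
Assume \eqref{H}. There are constants $\mathbf c>0$ and $0<c_P\le c_R\le c_D$ such that the following hold as $|x|\to\infty$, for every $\kappa<\min\{2,d-6\}$.
\begin{enumerate}
\item[(a)] $\tau(x)=\mathbf c|x|^{2-d}\,(1+O(|x|^{-\kappa}))$.
\item[(b)] For $Y=P$ and $Y=D$, uniformly in the integer $m$,
\[
|x|^2\,\Pp_x(Y=m)=\frac{\varpi}{c_Y}f_d\Big(\frac m{c_Y|x|^2}\Big)+O(|x|^{-\kappa}).
\]
Here $\varpi=1+(-1)^{m+\|x\|_1}$ for $Y=D$ in the nearest-neighbor model, and $\varpi=1$ otherwise.
\item[(c)] For every fixed $l>0$, uniformly in $t\in\mathbb R$,
\[
|x|^2\,\Pp_x(t\le R\le t+l)=\frac l{c_R}f_d\Big(\frac t{c_R|x|^2}\Big)+o(1).
\]
\end{enumerate}
\end{theorem}

The second theorem concerns the discrepancy
\[
\Delta=(\Delta_1,\Delta_2)=\Big(D-\frac{c_D}{c_P}P,\ R-\frac{c_R}{c_P}P\Big).
\]

\begin{theorem}\label{thm:fluct}
Assume \eqref{H}, and let $|x|\to\infty$.
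\begin{enumerate}
\item[(a)] If $d>8$, then under $\Pp_x$,
\[
\Big(\frac P{c_P|x|^2},\frac\Delta{|x|}\Big)\Longrightarrow\big(T_d,\sqrt{T_d}\,Z\big),
\]
where $Z$ is a centered Gaussian vector in $\mathbb R^2$, independent of $T_d$, with nonsingular covariance.
\item[(b)] Let $\fw=|x|\sqrt{\log|x|}$ if $d=8$, and $\fw=|x|^{4/3}$ if $d=7$. Then $\Delta/\fw$ is tight under $\Pp_x$, and every subsequential limit of $\Delta_1/\fw$ has a bounded density. In particular, (a) fails in these dimensions.
\end{enumerate}
\end{theorem}

{\bf Remark 1.} Together the two theorems imply the joint convergence in \cite[Theorem 1]{CCHS}. The hypothesis of that theorem is now the conclusion (a) of Theorem~\ref{thm:llt}. We do not use the results of \cite{CCHS} or \cite{BRH}.

{\bf Remark 2.} We do not identify the limit law of $\Delta/\fw$ when $d=7,8$. We expect it to be conditionally Gaussian for $d=8$ and conditionally $3/2$-stable for $d=7$. Nor do we verify \eqref{H} in any new case.

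\subsection{Application: the size of intrinsic spheres}
The expected volume of the critical intrinsic ball of radius $m$ is of order $m$ \cite{KN,Sap}. This does not imply that spheres have bounded expected size. Our method shows that the expected size converges. Let $z_d=\Gamma(d/2-1)/(2\pi^{d/2})$.

\begin{corollary}\label{cor:sphere}
Under \eqref{H}, $\ \E\,\#\{x:0\lra x,\ D(0,x)=m\}\to\mathbf c/(z_dc_D)$ as $m\to\infty$.
\end{corollary}

\subsection{Related Work}
Weak limits for clusters and their metrics are developed further in \cite{BRH,CCHS1,CCFK}. The closest nonperturbative work is by Blanc-Renaudie \cite{BR}. It follows from his results that the bound $\tau(x)\le C|x|^{2-d}$ implies the two-point asymptotics. He also proves a local limit theorem for the slightly subcritical two-point function, with any error exponent below $1/8$. He suggests estimating $\Pp(0\lra x,\,D(0,x)=m)$ as a further direction. His proof uses a Markov chain of pointed clusters and local modifications, and Section~\ref{sec:harm} has the same flavor. For two-point asymptotics with power-law errors under the perturbative hypotheses of the lace expansion, see Liu and Slade \cite{LS}. Stable fluctuations of distance and resistance on the trace of a random walk are proved in \cite{AOS}.

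Our expansion is a weighted form of the one of Hara and Slade \cite{HS}, and the diagram reductions follow the approach of \cite{HHS}. A different expansion that counts pivotal edges was proposed in \cite{HHHM}. Banach algebras were applied to the lace expansion in \cite{BHK}. Combining a spectral argument with Wiener's lemma is familiar from operator renewal theory \cite{Sar,Gou}.

\subsection{Outline of the proof}
We study the transform of $S(0,x)$ for connections that avoid a set $A$, as a function of $A$. Section~\ref{sec:exp} gives two linear equations for it. The first comes from cutting at the first pivotal edge, and involves a transfer operator $\cL$. The second is one step of a lace expansion, and involves an operator $\cK$. The usual lace expansion is the Neumann series of $\cK$, and requires $\cK$ to be small. We show instead that $\cK$ is a finite rank operator plus a small one. This leaves finitely many unknowns.

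Section~\ref{sec:harm} proves a Liouville theorem for $\cL$, which allows us to solve for these unknowns by Cramer's rule. The outcome is Theorem~\ref{thm:decon}, which writes the transform as a ratio of transforms of rapidly decaying measures. Section~\ref{sec:limit} inverts this ratio and proves Theorem~\ref{thm:llt}. Theorem~\ref{thm:fluct} and Corollary~\ref{cor:sphere} are proved in Sections~\ref{sec:fluct} and~\ref{sec:cor}.

\section{Preliminaries}
\subsection{Definitions and basic estimates}
We write $p=p_c$, $\jb x=1+|x|$, $B(x,r)$ for the $\ell^\infty$ ball, and $B(r)=B(0,r)$. The symbol $\lesssim$ denotes an inequality up to a constant. The cluster of $x$ is $\cC(x)$, and $\cC=\cC(0)$. We write $x\Leftrightarrow y$ if $x=y$ or there are two edge-disjoint open paths from $x$ to $y$. The words ``off $A$'', and a superscript $A$, refer to the graph with the vertices of $A$ deleted.

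Fix $\rho$ with $2d/3<\rho<\min\{\rho_0,d-2\}$, and set
\[
g(x)=\jb x^{-\rho},\qquad b=d-\rho\in(2,d/3),\qquad q_*=d/b-2>1.
\]
For $\alpha\ge\beta>0$, we have \cite[Proposition 1.7]{HHS}
\begin{equation}\label{eq:conv}
\jb\cdot^{-\alpha}*\jb\cdot^{-\beta}\lesssim
\begin{cases}\jb\cdot^{-\beta},&\alpha>d,\\ \jb\cdot^{d-\alpha-\beta},&\alpha<d<\alpha+\beta.\end{cases}
\end{equation}
Thus $g*g\lesssim\jb\cdot^{2b-d}$ and $g*g*g\lesssim\jb\cdot^{3b-d}$. For $L\ge\jb{y-y'}$ we have
\begin{align}
g(y-s)g(s-y')(L+|s-y|)^\gamma&\lesssim g(y-y')L^\gamma\big[g(y-s)+g(s-y')\big],&&0\le\gamma\le\rho,\label{eq:merge}\\
\sum_sg(y-s)g(s-y')(L+|s-y|)^\gamma&\lesssim\jb{y-y'}^{2b-d}L^\gamma,&&0\le\gamma<d-2b.\label{eq:split}
\end{align}
The first bound holds because one of $|s-y|,|s-y'|$ is at least $|y-y'|/2$ and $r^{-\rho}(L+r)^\gamma$ decreases in $r$. The second follows from \eqref{eq:conv}.

By \eqref{H} the triangle condition holds. Hence all clusters are finite \cite{BA}, and the expected cluster size at $p'<p$ is of order $(p-p')^{-1}$ \cite{AN}. For $0<z<1$ let $\chi_z=\sum_x\E[z^{D(0,x)};0\lra x]$. Retaining each open edge with probability $z$, as in \cite{Sap}, shows that $\chi_z$ is at most the expected cluster size at $zp$. Therefore
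\begin{equation}\label{eq:chi}
\chi_z\lesssim(1-z)^{-1},\qquad\chi_z\uparrow\infty\quad\text{as }z\uparrow1.
\end{equation}
If $D(0,u)\le n$ and $a\in\cC$, then $\{D(0,s)\le n\}\circ\{s\lra u\}\circ\{s\lra a\}$ occurs for some $s$. Apply the BK inequality \cite{BK}, multiply by $(1-z)z^n$, and sum. For any $\phi\ge0$ this gives
\begin{equation}\label{eq:tree}
\sum_u\E\Big[z^{D(0,u)}\sum_{a\in\cC}\phi(a-u);\,0\lra u\Big]\le\chi_z\sum_y\phi(y)\,(\tau*\tau)(y).
\end{equation}

\subsection{Additive Quantities}
The vector $S(x,y)$ depends only on the edges lying on simple open paths from $x$ to $y$, and $P\le R\le D$. Let $\E^{uv}$ denote expectation with the ordered bond $(u,v)$ closed, and let $\one=(1,1,1)$. This bond is an open pivotal for $0\lra x$, crossed from $u$ to $v$, exactly when it is open and, after closing it, $u\in\cC$ and $v\lra x$ off $\cC$. In that case
\begin{equation}\label{eq:add}
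S(0,x)=S(0,u)+\one+S^{\cC}(v,x).
\end{equation}
Given $\cC$ and its open edges, the edges not touching $\cC$ form an independent percolation. The same statements hold off any set $A$.

\subsection{Diagrams}
A \emph{diagram} $\cD$ is a finite connected multigraph whose vertices are placed at points of $\Zd$. Its edges are called \emph{lines}. It \emph{occurs} if the ends of its lines are joined by edge-disjoint open paths. Let $|\cD|$ be the product of $g(y-y')$ over its lines $yy'$, and let $L(\cD)$ be one plus the diameter of its vertex set. By the BK inequality, $\Pp(\cD)\lesssim|\cD|$. Let $\ell(v,u)$ be the largest number of vertices on a simple open path from $v$ to $u$.

\begin{lemma}\label{lem:diag}
The following hold, with constants depending on the number of lines.
\begin{enumerate}
\item[(i)] Form $\cD'$ by subdividing two different lines of $\cD$ at $s$ and $s'$ and adding the \emph{rung} $ss'$. Uniformly in $0\le\gamma\le\rho$, we have $\sum_{s,s'}|\cD'|L(\cD')^\gamma\lesssim|\cD|L(\cD)^\gamma$.
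\item[(ii)] Let $v,u$ be vertices of $\cD$, and let $0\le q\le j$, where $j$ is an integer with $(j+1)b<d$. Then $\E[\ell(v,u)^q;\cD]\lesssim|\cD|L(\cD)^{bq}$. In particular this holds for all $q\le q_*$.
\item[(iii)] There are $\eps_r\to0$ such that $\Pp(\cD,\ \cC(v)\not\subset B(v,r))\lesssim\eps_r|\cD|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply \eqref{eq:merge} at $s'$ and at $s$, and use that $g*g*g$ is bounded.

For (ii), suppose that $\cD$ occurs and that $y$ lies on a simple open path from $v$ to $u$. Follow this path from $y$ in both directions until it meets the paths realizing $\cD$, at $s$ and $s'$. Then a diagram $\cD'$ occurs which is formed by subdividing a line at $s$, subdividing a line at $s'$, and adding the lines $sy$ and $ys'$. For $\gamma<d-2b$,
\[
\sum_{s,s',y}|\cD'|L(\cD')^\gamma\lesssim|\cD|L(\cD)^{\gamma+b}.
\]
To see this, first sum over $y$ by \eqref{eq:split}, which leaves $\jb{s-s'}^{2b-d}$. By \eqref{eq:merge} and $3b<d$, the sum over $s'$ then restores the subdivided line at bounded cost. By \eqref{eq:split}, the sum over $s$ restores the other line at cost $L(\cD)^b$. Now $\ell(v,u)^j$ is at most the number of $j$-tuples of such points $y$. Applying the display with $\gamma=0,b,\dots,(j-1)b$ proves the case $q=j$. H\"older's inequality gives the rest.

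For (iii), the probability is at most $\min\{C|\cD|^{\rho_0/\rho},\Pp(\cC\not\subset B(r))\}$. Take $\eps_r=\Pp(\cC\not\subset B(r))^{1-\rho/\rho_0}$.
\end{proof}

Let $\cE(v,a,u)=\{v\lra u,\ a\Leftrightarrow u\}$. On this event, follow a path from $v$ until it meets two disjoint paths from $a$ to $u$, at $t$. Then the diagram with lines $vt,ta,tu,au$ occurs. Accordingly, define
\[
w_\gamma(v,a,x)=\sum_tg(v-t)g(t-a)g(t-x)g(a-x)\,L(v,t,a,x)^\gamma,\qquad W_\gamma(A,v,x)=\sum_{a\in A}w_\gamma(v,a,x).
\]
For $0\le\gamma<d-2b$,
\begin{equation}\label{eq:w}
w_\gamma(0,0,x)\lesssim\jb x^{\gamma-2\rho},\qquad\sum_xw_\gamma(v,a,x)\asymp\jb{v-a}^{\gamma-\rho}.
\end{equation}
The first bound follows from \eqref{eq:conv}. For the second, use \eqref{eq:split} for $x$ and \eqref{eq:merge} for $t$; the term $t=x=a$ gives the lower bound.

\begin{lemma}\label{lem:key}
If $q,\gamma\ge0$ and $\gamma+bq<d-2b$, then, summing over ordered bonds,
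\[
\sum_{(u,v')}\E\big[\ell(v,u)^q\,W_\gamma(\cC(v),v',x);\ \cE(v,a,u)\big]\lesssim w_{\gamma+bq}(v,a,x).
\]
If $q=0$ and we add the condition $\cC(v)\not\subset B(v,r)$, the bound is $C\eps_rw_\gamma(v,a,x)$, with $C$ independent of $\gamma$.
\end{lemma}
\begin{proof}
Suppose that $\cE(v,a,u)$ occurs and $a'\in\cC(v)$. Then the diagram $vt,ta,tu,au$ occurs with one of its lines subdivided at some $s$ and with an extra line $sa'$. Bound the expectation by Lemma~\ref{lem:diag}(ii) or (iii). The factor $w_\gamma(v',a',x)\asymp w_\gamma(u,a',x)$ adds the lines $ut',t'a',t'x,a'x$. Bound both diameters by that of the combined diagram.

We now use Lemma~\ref{lem:diag}(i) twice. Deleting the rung $t'a'$ leaves the lines $ux$ and $sx$. If $s$ lies on $vt$ or $ta$, we then delete the rung $tu$, which leaves $vs,sa,sx,ax$. If $s$ lies on $tu$ or $au$, we delete the rung $su$, which leaves $vt,ta,tx,ax$. In each case the result is the diagram defining $w_{\gamma+bq}(v,a,x)$.
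\end{proof}

\subsection{Deconvolution Theorem}
Let $\Theta$ be the set of $\theta=(k,\lambda)$ with $k\in(\mathbb R/2\pi\mathbb Z)^d$ and $\lambda=(\lambda_P,\lambda_D,\lambda_R)\in\mathbb C^3$, where each $\re\lambda_Y\ge0$. Let $\Theta_+$ be the dense subset where $\re\lambda_D>0$. The coordinate vectors of $\mathbb C^3$ are $\ee_P,\ee_D,\ee_R$. Put
\[
\xi_\theta(x,m)=e^{ik\cdot x-\lambda\cdot m},\qquad G_\lambda(x)=\E[e^{-\lambda\cdot S(0,x)};0\lra x],\qquad\hat G(\theta)=\sum_xe^{ik\cdot x}G_\lambda(x).
\]
By \eqref{eq:chi}, the last sum converges absolutely on $\Theta_+$.

\begin{definition}
Let $\cB$ be the set of functions $\theta\mapsto\sum_x\int\xi_\theta(x,m)\Pi(x,dm)$, where the $\Pi(x,\cdot)$ are real signed measures on $\mathbb Z_+^2\times\mathbb R_+$ satisfying
\[
\int(1+|m|)^q\,|\Pi|(x,dm)\le C_q\jb x^{bq-2\rho}\qquad\text{for all }0\le q<q_*.
\]
\end{definition}
Since $2\rho-bq>d$, the estimate \eqref{eq:conv} shows that $\cB$ is an algebra.

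Call $\theta=(k,-is)$, with $s\in\mathbb R^3$, \emph{resonant} if $s_R=0$, $s_P\in2\pi\mathbb Z$, and either $(k,s_D)\equiv0$ or, in the nearest-neighbor model only, $(k,s_D)\equiv(\pi,\dots,\pi)$ modulo $2\pi$.

\begin{theorem}\label{thm:decon}
Assume \eqref{H}.
\begin{enumerate}
\item[(a)] For each nonresonant $\theta_0=(k,-is)$, there are $F',N'\in\cB$ with $F'\hat G=N'$ on $\Theta_+$ and $F'(\theta_0)\ne0$.
\item[(b)] There are $F,N\in\cB$, invariant under the lattice symmetries acting on $k$, with $F\hat G=N$ on $\Theta_+$, $F(0)=0$ and $N(0)=1$. Moreover
\[
F(0,\lambda)=\mu\cdot\lambda+o(|\lambda|),\qquad F(k,0)=\tfrac12\sigma^2|k|^2+o(|k|^2),
\]
where $0<\mu_P\le\mu_R\le\mu_D$ and $\sigma^2>0$.
\end{enumerate}
\end{theorem}

\section{Expansion}\label{sec:exp}
A \emph{state} is a set $A\subset\Zd$ with $V(A):=1+\sum_{a\in A}g(a)<\infty$. We use the metric $\dist(A,A')=\sum_{a\in A\triangle A'}g(a)$, in which finite states are dense. For a function of states, let $\|f\|=\sup|f|/V$. Call $f$ \emph{local} if it depends only on $A\cap B(K)$ for some $K$. Let $X$ be the closure of the local functions in this norm. Functions in $X$ are continuous, and $X$ is closed under $f\mapsto|f|$.

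\subsection{Two identities}
For $\theta\in\Theta_+$, define the bounded function
\[
\hat G_\theta(A)=\sum_x\E\big[\xi_\theta(x,S^A(0,x));\ 0\lra x\text{ off }A\big],
\]
so that $\hat G_\theta(\varnothing)=\hat G(\theta)$. For $\theta\in\Theta$, define
\begin{align*}
I_\theta(A)&=\sum_u\E\big[\xi_\theta(u,S^A(0,u));\ 0\Leftrightarrow u\text{ off }A\big],\\
\cL_\theta f(A)&=p\sum_{(u,v)}\E^{uv}\big[\xi_\theta(v,S^A(0,u)+\one)\,f((A\cup\cC^A)-v);\ 0\Leftrightarrow u\text{ off }A,\ v\notin A\cup\cC^A\big].
\end{align*}
Cutting at the first pivotal bond and using \eqref{eq:add} gives the first identity,
\begin{equation}\label{eq:first}
\hat G_\theta=I_\theta+\cL_\theta\hat G_\theta.
\end{equation}
By the same decomposition, $\cL_\theta^n$ is given by the formula for $\cL_\theta$ with $0\Leftrightarrow u$ replaced by ``$0\lra u$ with exactly $n-1$ pivotal edges''. We write $\cL=\cL_0$. We let $\cL^{(Y)}$ be $\cL$ with the extra factor $Y^A(0,u)+1$ in the expectation, so that $\cL=\cL^{(P)}\le\cL^{(R)}\le\cL^{(D)}$.

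For the second identity, suppose that $0\lra x$, with pivotal bonds $(u_1,v_1),\dots,(u_n,v_n)$ in order. Put $v_0=0$ and $u_{n+1}=x$. Let $\xi_i=e^{-\lambda\cdot S(v_i,u_{i+1})}$. Let $\xi_i^A$ be the same quantity off $A$, taken to be zero if there is no connection off $A$. Define
\[
\Phi^A(x)=e^{-n\lambda\cdot\one}\,\xi_0^A\cdots\xi_{n-1}^A\,(\xi_n^A-\xi_n),
\]
with $\Phi^A(x)=0$ if $0\not\lra x$. We use additivity and the telescoping sum
\[
\prod_i\xi_i^A-\prod_i\xi_i=\sum_i\prod_{j<i}\xi_j^A\;(\xi_i^A-\xi_i)\prod_{j>i}\xi_j.
\]
With the same convention for missing connections, they give
\[
e^{-\lambda\cdot S^A(0,x)}-e^{-\lambda\cdot S(0,x)}=\Phi^A(x)+\sum_{i=1}^n\Phi^A(u_i)\,e^{-\lambda\cdot(\one+S(v_i,x))}.
\]
Note that the factor after $u_i$ does not involve $A$. Taking expectations and using \eqref{eq:add}, we obtain
\begin{equation}\label{eq:second}
\hat G_\theta=\hat G(\theta)+J_\theta+\cK_\theta\hat G_\theta,
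\end{equation}
where
\[
J_\theta(A)=\sum_ue^{ik\cdot u}\E[\Phi^A(u)],\qquad
\cK_\theta f(A)=p\sum_{(u,v)}\xi_\theta(v,\one)\,\E^{uv}\big[\Phi^A(u)f(\cC-v);\ v\notin\cC\big].
\]

If $\xi_n^A\ne\xi_n$, then some $a\in A$ lies on a simple open path from $v_n$ to $x$. No edge of this path is a bridge, so $a\Leftrightarrow x$. Thus $\Phi^A(u)$ vanishes outside $\bigcup_{a\in A}\cE(0,a,u)$. It is a signed sum of at most two terms $e^{-\lambda\cdot m}$, and every coordinate of such a \emph{mark} $m$ is at most $\ell(0,u)$.

Split $\cK_\theta=\cK_\theta^0+\cK_\theta^1$ according to whether $\cC\subset B(r)$ or not.

\begin{lemma}\label{lem:ops}
We have $I_\theta,J_\theta\in X$. The operators $\cL_\theta,\cL^{(Y)},\cK_\theta^0,\cK_\theta^1$ are bounded for $\|\cdot\|$ and preserve $X$. All of these objects are norm-continuous in $\theta\in\Theta$. Moreover,
\[
\|\cK_\theta^1\|\lesssim\eps_r,\qquad\|\cL_\theta-\cL\|\lesssim|\theta|,\qquad\Big\|\cL_{(0,\lambda)}-\cL+\sum_Y\lambda_Y\cL^{(Y)}\Big\|=o(|\lambda|).
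\]
\end{lemma}
\begin{proof}
When bounding increasing functions, we may replace $\E^{uv}$ by $\E$. If $u\in\cC$, then $V(\cC-v)\lesssim\sum_xW_0(\cC,v,x)$ by \eqref{eq:w}. Summing Lemma~\ref{lem:key} over $x$ therefore gives $\|\cK_\theta^1\|\lesssim\eps_r$. The function $\cK_\theta^0f$ is local, and is a finite sum of terms continuous in $\theta$. Letting $r\to\infty$ proves the claims about $\cK$. The same truncation works for $J$, by Lemma~\ref{lem:diag}(iii) and \eqref{eq:w}.

For $q<q_*$ we have
\[
\sum_{(u,v)}\E\big[\ell(0,u)^q\,V((A\cup\cC)-v);\ 0\Leftrightarrow u\big]\lesssim V(A).
\]
Indeed, Lemma~\ref{lem:key} for the event $\cE(0,0,u)$, summed over $x$, bounds the contribution of $\cC$. A point $a\in A$ contributes $\lesssim\sum_u\jb u^{bq-2\rho}g(a-u)\lesssim g(a)$. Since $q_*>1$ and $|v|\lesssim\ell(0,u)$, this gives the bounds and continuity for $\cL$ and $I$. Finally, for local $f$, restricting the expectation to $\cC\subset B(K)$ produces a local function, with an error that tends to zero uniformly as $K\to\infty$. The same is true of $I_\theta$.
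\end{proof}

\subsection{Reduction to finitely many states}
We fix $r$ so large that the constants $C\eps_r$ arising from Lemmas~\ref{lem:key} and~\ref{lem:ops} are at most $1/2$. The function $\cK_\theta^0f$ involves the values of $f$ at only finitely many finite states $A_1,\dots,A_n$. Put $A_0=\varnothing$, and define
\[
Q_*=(1-\cK_\theta^1)^{-1}J_\theta,\qquad Q_0=(1-\cK_\theta^1)^{-1}1,\qquad Q_j=(1-\cK_\theta^1)^{-1}\cK_\theta^0\,1_{\{A_j\}}\quad(1\le j\le n).
\]
These are continuous functions from $\Theta$ to $X$. By \eqref{eq:second},
\begin{equation}\label{eq:finite}
\hat G_\theta=Q_*+\sum_{j=0}^n\hat G_\theta(A_j)\,Q_j\qquad\text{on }\Theta_+.
\end{equation}

\begin{lemma}\label{lem:alg}
Let $A$ be finite and $j\in\{*,0,\dots,n\}$. As functions of $\theta$, the quantities $I_\theta(A)$, $Q_j(A)$ and $\cL_\theta Q_j(A)$ belong to $\cB$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:diag}(ii), each of $J_\theta$, $\cK_\theta^11$ and $\cK_\theta^01_{\{A_j\}}$ is the transform of measures $\Pi^A$ with
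\begin{equation}\label{eq:PiA}
\int(1+|m|)^q|\Pi^A|(x,dm)\lesssim W_{bq}(A,0,x),\qquad q<q_*.
\end{equation}
Apply $(\cK_\theta^1)^i$ to one of these functions. The total mark is a sum of $i+1$ marks, so its $q$th power is at most $(i+1)^q$ times the sum of their $q$th powers. For each term, use Lemma~\ref{lem:key} $i$ times, starting from the innermost factor. At least $i-1$ of these applications gain a factor $C\eps_r$. The Neumann series therefore converges, and \eqref{eq:PiA} holds for $Q_0-1$ and for every other $Q_j$. For fixed finite $A$, we have $W_{bq}(A,0,x)\lesssim\jb x^{bq-2\rho}$ by \eqref{eq:w}.

For fixed finite $A$ we also have $W_\gamma(A\cup\cC^A,v,x)\lesssim W_\gamma(\cC,v,x)$, because $0\in\cC$. One more application of Lemma~\ref{lem:key}, for the event $\cE(0,0,u)$, thus handles the factor $\cL_\theta$. The terms $I_\theta$ and $\cL_\theta1$ are covered by the bound $\E[\ell(0,u)^q;0\Leftrightarrow u]\lesssim\jb u^{bq-2\rho}$.
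\end{proof}

\section{Control of harmonic functions}\label{sec:harm}
\subsection{An invariant functional}
Write $\cL_z$ and $I_z$ for the objects at $\theta=(0,-\log z\,\ee_D)$, and let $U_z=\sum_{i\ge0}\cL_z^i$. Explicitly,
\begin{equation}\label{eq:U}
U_zf(A)=f(A)+p\sum_{(u,v)}\E^{uv}\big[z^{D^A(0,u)+1}f((A\cup\cC^A)-v);\ u\in\cC^A,\ v\notin A\cup\cC^A\big].
\end{equation}
Since $D^A\ge D$, \eqref{eq:tree} gives $U_zV(A)\le C_A\chi_z$ for finite $A$. The positive functionals $f\mapsto U_zf(\varnothing)/\chi_z$ on $X$ are therefore uniformly bounded. Let $\fm$ be a weak-$*$ limit point as $z\uparrow1$. We have $U_z\cL_z=U_z-1$, and $U_zI_z(\varnothing)=\chi_z$ by \eqref{eq:first}. Hence
\begin{equation}\label{eq:inv}
\fm(\cL f)=\fm(f)\quad(f\in X),\qquad\fm(I_0)=1.
\end{equation}
Let $\Lambda=\{-j\ee_1:j\ge1\}$. This is the state seen from the tip of a half-line.

\begin{lemma}\label{lem:supp}
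For each $\eta>0$ there is $c>0$ such that $\fm(f)\ge c\inf\{f(A):\dist(A,\Lambda)\le\eta\}$ for all nonnegative $f\in X$.
\end{lemma}
\begin{proof}
Fix $K$ large. Give each pair consisting of a configuration and a vertex $u\in\cC$ the weight $z^{D(0,u)}$, so that the total mass is $\chi_z$. By \eqref{eq:tree} and Markov's inequality, for $z$ near $1$ at least half of this mass comes from pairs with
\[
u\notin B(2K),\qquad\sum_{a\in\cC\setminus B(u,K)}g(a-u)\le CK^{3b-d}.
\]
Given such a pair, take the first edge by which a geodesic from $0$ to $u$ enters $B(u,K)$. Close every other edge touching this box. Then open a path of length $O(K)$ in the box from that edge to $u$, whose intersection with $B(u,K/2)$ is $\{u-j\ee_1:0\le j\le K/2\}$.

With $v=u+\ee_1$, the new cluster satisfies $\dist(\cC-v,\Lambda)\lesssim K^{3b-d}+K^{1-\rho}$, which is below $\eta$ for large $K$. The distance $D(0,u)$ increases by $O(K)$ at most. Since only boundedly many edges are changed, the new pairs have mass at least $c(K)\chi_z$. The claim follows from \eqref{eq:U}.
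\end{proof}

\subsection{A Liouville theorem}
Let $H\ni0$ be a finite connected subgraph disjoint from a state $A$. Let $(u,v)$ be a bond with $u\in H$ and $v\notin A\cup H$. The event that $H$ is the open cluster of $0$ off $A$ gives a term of positive weight in some power of $\cL$. We call this term a \emph{transition} from $A$ to $(A\cup H)-v$. Its displacement is $v$, and its mark is $S(0,u)+\one$, computed in $H$. A \emph{straight step} is the transition with $H=\{0\}$ and $v=\ee_1$.

\begin{proposition}\label{prop:liouville}
Let $\theta=(k,-is)$ with $s\in\mathbb R^3$. If $f\in X$ is nonzero and $\cL_\theta f=f$, then $f(\Lambda)\ne0$ and $\theta$ is resonant.
\end{proposition}
\begin{proof}
The function $\cL^i|f|-|f|$ is nonnegative, and $\fm$ annihilates it by \eqref{eq:inv}. By Lemma~\ref{lem:supp} and continuity, it vanishes at $\Lambda$. So $|\cL_\theta^if(\Lambda)|=\cL^i|f|(\Lambda)$ for all $i$. For every transition from $\Lambda$ to a state $A'$, with displacement $v$ and mark $m$, it follows that
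\begin{equation}\label{eq:align}
\xi_\theta(v,m)f(A')\text{ is a nonnegative multiple of }f(\Lambda).
\end{equation}

{\bf Case A: $f(\Lambda)=0$.} Then $f$ vanishes on all states reachable from $\Lambda$, and so does $f_1=\cL^{(D)}|f|\in X$. From $|f|\le\cL|f|$ we get $(1-\cL_z)|f|\le(\cL-\cL_z)|f|\le(1-z)f_1$. Hence
\[
|f(A)|\le(1-z)U_zf_1(A)\qquad\text{for finite }A.
\]
Given $\eps>0$, choose a function within $\eps$ of $f_1$ in norm which depends only on the box $B(K)$. Consider a state $A'=(A\cup\cC^A)-v$ in \eqref{eq:U} with $|v|$ large. Let $l\ge\|v\|_\infty$ be the largest $\ell^\infty$ norm of a point of $\cC^A-v$. Add to $\cC^A-v$ a path of length $O(l)$ on the boundary of $B(l+1)$, from a neighbor of such a point to $-(l+1)\ee_1$. Add also the half-axis beyond $-(l+1)\ee_1$.

The resulting state $A''$ is reachable from $\Lambda$, agrees with $A'$ on $B(K)$, and has $V(A'')\le V(A')+C$. Thus $f_1(A')\le C\eps V(A')$. The terms of \eqref{eq:U} with $|v|$ bounded have a sum that is bounded uniformly in $z$. Letting $z\uparrow1$ and using \eqref{eq:chi}, we get $|f(A)|\le C_A\eps$. So $f$ vanishes on finite states, and hence everywhere. This case is impossible.

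{\bf Case B: $f(\Lambda)\ne0$.} Take a transition from $\Lambda$ that can be followed by any number $j$ of straight steps. The resulting states tend to $\Lambda$ as $j\to\infty$. By \eqref{eq:align}, $\xi_\theta(v,m)\xi_\theta(\ee_1,\one)^j\to1$, which forces $\xi_\theta(v,m)=1$.

First take for $H$ a cycle of length $2l$ through the edge $\{0,\ee_1\}$, with $u=\ee_1$ and $v=2\ee_1$. Comparing with two straight steps gives $s_P+s_R/(2l)\in2\pi\mathbb Z$ for all $l\ge2$. So $s_P\in2\pi\mathbb Z$ and $s_R=0$. Next take $H=\{0\}$, with $v=\ee_1$ or $v=\pm\ee_j$, $j\ge2$. This gives $2s_D\equiv0$ and $k_j\equiv s_D$ for every $j$. If the model is not nearest-neighbor, the choice $v=\ee_1+\ee_2$ also gives $3s_D\equiv0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decon}}
For $(\beta_0,\dots,\beta_n,\alpha)\in\mathbb C^{n+2}$, put $f=\alpha Q_*+\sum_j\beta_jQ_j\in X$. Consider the homogeneous linear system
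\begin{equation}\label{eq:system}
f(A_j)=\beta_j\quad(0\le j\le n),\qquad f(A)-\cL_\theta f(A)=\alpha I_\theta(A)\quad(A\text{ finite}).
\end{equation}
Its coefficients lie in $\cB$ by Lemma~\ref{lem:alg}. By density, any solution satisfies $f-\cL_\theta f=\alpha I_\theta$ on all states. On $\Theta_+$, the vector $(\hat G_\theta(A_0),\dots,\hat G_\theta(A_n),1)$ is a solution, by \eqref{eq:first} and \eqref{eq:finite}.

Choose any $n+1$ of the equations, and let $(N_0,\dots,N_n,F)$ be their signed maximal minors. These belong to $\cB$, and Cramer's rule gives
\begin{equation}\label{eq:cramer}
N_j(\theta)=F(\theta)\,\hat G_\theta(A_j)\qquad\text{on }\Theta_+.
\end{equation}
So the vector of minors solves the whole system on $\Theta_+$, and by continuity on $\Theta$.

\paragraph{Nonresonant points.} At a nonresonant $\theta_0$, Proposition~\ref{prop:liouville} shows that the only solution with $\alpha=0$ is zero. We can therefore choose the equations so that $F(\theta_0)\ne0$. This proves (a).

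\paragraph{The origin.} At $\theta=0$, applying $\fm$ to $f-\cL f=\alpha I_0$ shows that every solution has $\alpha=0$. By Proposition~\ref{prop:liouville}, a solution is then determined by $f(\Lambda)$, so the system has rank at least $n+1$. Choose $n+1$ equations that are independent at $0$. Their minors do not all vanish there, while $F(0)=0$.

At $\theta=(0,\eps\ee_D)$ we have $0\le\hat G_\theta(A)\le\hat G(\theta)$, so $|N_j|\le|N_0|$. Hence $N_0(0)\ne0$. We normalize so that $N_0(0)=1$, and put $N=N_0$.

Let $h_\theta=FQ_*+\sum_jN_jQ_j$. This is a continuous map from $\Theta$ to $X$, equal to $F\hat G_\theta$ on $\Theta_+$, and
\begin{equation}\label{eq:h}
h_\theta-\cL_\theta h_\theta=F(\theta)I_\theta.
\end{equation}
The function $h=h_0$ is the limit of $\hat G_\theta/\hat G(\theta)$ along $\theta=(0,\eps\ee_D)$. Thus $0\le h\le1$, $h(\varnothing)=1$ and $\cL h=h$. Proposition~\ref{prop:liouville} gives $h(\Lambda)>0$, and Lemma~\ref{lem:supp} gives $\fm(h)>0$. Applying $\fm$ to \eqref{eq:h},
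\begin{equation}\label{eq:Fformula}
F(\theta)\,\fm(I_\theta)=\fm\big((\cL-\cL_\theta)h_\theta\big).
\end{equation}
By Lemma~\ref{lem:ops}, $F(0,\lambda)=\mu\cdot\lambda+o(|\lambda|)$ with $\mu_Y=\fm(\cL^{(Y)}h)$. In particular $0<\fm(h)=\mu_P\le\mu_R\le\mu_D$.

Finally, average $F$ and $N$ over the lattice symmetries. This preserves $F\hat G=N$, and changes nothing at $k=0$.

\paragraph{Positivity of $\sigma^2$.} Write $F(k,\lambda)=\sum_ye^{ik\cdot y}F_\lambda(y)$. Since $2\rho>d+2$, we may define $\sigma^2(\lambda)=-d^{-1}\sum_y|y|^2F_\lambda(y)$ and $\sigma^2=\sigma^2(0)\in\mathbb R$. By the definition of $\cB$,
\begin{equation}\label{eq:sigma}
|\sigma^2(\lambda)-\sigma^2|\lesssim|\lambda|^q\qquad\text{if }0\le q\le1\text{ and }2+bq<d-2b.
\end{equation}
As $3b<d$, we can take $q\in(1-2/b,1)$ here.

Let $\lambda=\eps\ee_D$ and $z=e^{-\eps}$, so that $F(0,\lambda)\asymp\eps$ and $\chi_z\asymp1/\eps$. Differentiating $\hat G=N/F$ twice at $k=0$ gives
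\[
\varrho^2:=\chi_z^{-1}\sum_x|x|^2G_\lambda(x)=d\,\sigma^2(\lambda)/F(0,\lambda)+O(1).
\]
If $\sigma^2\le0$, then $\varrho^2\lesssim\eps^{q-1}$. By Markov's inequality,
\[
\eps^{-1}\lesssim\chi_z\le2\sum_{|x|\le2\varrho}\tau(x)\lesssim(1+\varrho)^b\lesssim\eps^{-b(1-q)/2}.
\]
This is false for small $\eps$, because $b(1-q)/2<1$. \qed

\section{Limit Statements}\label{sec:limit}
\subsection{Brownian Motion}
Put $\mathbf c=z_d/\sigma^2$, $c_Y=\mu_Y/\sigma^2$ and $\psi_d(s)=\E e^{-sT_d}$. For $\re M\ge0$, the inverse Fourier transform on $\mathbb R^d$ of $(\frac12\sigma^2|k|^2+M)^{-1}$ is
\[
\int_0^\infty e^{-Mt}\,\frac{e^{-|x|^2/(2\sigma^2t)}}{(2\pi\sigma^2t)^{d/2}}\,dt=\mathbf c|x|^{2-d}\,\psi_d(M|x|^2/\sigma^2).
\]
Integration by parts in \eqref{eq:fd} shows that $\psi_d(s)$ decays faster than any power of $|s|$ on $\re s\ge0$.

Fix $\kappa\in(0,2)$ with $1+\kappa/2<q_*$. Then $2\rho>d+2+\kappa$. By the definition of $\cB$ and \eqref{eq:sigma},
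\begin{equation}\label{eq:taylor}
|F(0,\lambda)-\mu\cdot\lambda|\lesssim|\lambda|^{1+\kappa/2},\qquad|\sigma^2(\lambda)-\sigma^2|\lesssim|\lambda|^{\kappa/2}.
\end{equation}

Let $\cW$ be the algebra of functions $\varphi$ on $\mathbb R^d$ whose inverse Fourier transform satisfies $\|\varphi\|_{\cW}:=\sup_x\jb x^{2\rho}|\check\varphi(x)|<\infty$. We need a uniform version of Wiener's lemma, and include the standard proof.

\begin{lemma}\label{lem:wiener}
Fix $\zeta\in C_c^\infty(\mathbb R^d)$ and $c>0$. If $\varphi$ ranges over a bounded subset of $\cW$ and $|\varphi|\ge c$ on the support of $\zeta$, then $\zeta/\varphi$ is bounded in $\cW$.
\end{lemma}
\begin{proof}
By a partition of unity, it suffices to work on a ball of small fixed radius $\delta$ about a point $k_0$ of the support. Let $\zeta_1\in C_c^\infty$ equal $1$ on the unit ball, and put $\varphi_1(k)=\zeta_1((k-k_0)/\delta)\,(1-\varphi(k)/\varphi(k_0))$. Then
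\[
\|\check\varphi_1\|_1\lesssim\delta\int|x||\check\varphi(x)|\,dx,
\]
which is at most $1/2$ for a uniform choice of $\delta$. Hence $\|\varphi_1^j\|_{\cW}\le j^{2\rho+1}2^{1-j}\|\varphi_1\|_{\cW}$. On the ball, $1/\varphi=\varphi(k_0)^{-1}\sum_j\varphi_1^j$.
\end{proof}

Combining this lemma with Theorem~\ref{thm:decon}(a) and compactness gives the following. Let $\zeta$ be smooth on the torus, and suppose $(k,-is)$ is nonresonant for all $k$ in its support and all $s$ in a compact set $E$. Then
\begin{equation}\label{eq:nonres}
\int\zeta(k)\,\hat G(k,\lambda)\,e^{-ik\cdot x}\,dk=O(\jb x^{-2\rho}),
\end{equation}
uniformly for $\lambda$ near $-iE$ with $(k,\lambda)\in\Theta_+$. When $\zeta\equiv1$, this bounds $G_\lambda(x)$, and the bound extends to $\lambda\in-iE$ by continuity.

\begin{proposition}\label{prop:gauss}
There is $\eta_0>0$ with the following property. Suppose that $(0,\lambda)\in\Theta$, $M\ne0$, $\re M\ge0$, and $\eta:=|\lambda|^{\kappa/2}+|F(0,\lambda)/M-1|<\eta_0$. Then for $x\ne0$,
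\[
\big||x|^{d-2}G_\lambda(x)-\mathbf c\,\psi_d(M|x|^2/\sigma^2)\big|\lesssim\frac{\eta+|x|^{-\kappa}}{(1+|M||x|^2)^2}.
\]
\end{proposition}
\begin{proof}
By continuity we may assume $\re\lambda_D>0$. We suppress $\lambda$ and put $F^\circ(k)=\frac12\sigma^2|k|^2+M$, so that $|F^\circ(k)|\gtrsim|k|^2+|M|$. For fixed $\zeta\in C_c^\infty$ and $1\le l\le|M|^{-1/2}$, we claim that
\begin{equation}\label{eq:scaled}
\big\|\zeta(k)\,l^2(F-F^\circ)(k/l)\big\|_{\cW}+\big\|\zeta(k)(N(k/l)-1)\big\|_{\cW}\lesssim\eta+l^{-\kappa}.
\end{equation}
By symmetry,
\[
(F-F^\circ)(k)=F(0,\lambda)-M+\tfrac12(\sigma^2(\lambda)-\sigma^2)|k|^2+\sum_yF_\lambda(y)\big[\cos(k\cdot y)-1+\tfrac12(k\cdot y)^2\big].
\]
The terms outside the sum contribute $O(\eta)$. For $|y|\le l$, the rescaled bracket times $\zeta$ has norm $O(|y/l|^4)$, so these $y$ contribute $O(l^{-\kappa})$. For $|y|>l$, the polynomial terms contribute $O(l^{2+d-2\rho})$. The cosine term has inverse transform
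\[
\lesssim l^2\sum_{|y|>l}|y|^{-2\rho}|\check\zeta(x-y/l)|\lesssim l^{2+d-2\rho}\jb x^{-2\rho}.
\]
The bound for $N$ is proved in the same way, expanding only to order zero. This gives \eqref{eq:scaled}.

Let $\zeta_0$ be smooth, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Fix a large power of two $l_1$, and let $l_2$ be the largest power of two not exceeding $|M|^{-1/2}$. For small $\eta_0$ we have $l_2\ge l_1$. Summing over powers of two,
\[
\zeta_0(l_1k)=\zeta_0(l_2k)+\sum_{l_1\le l<l_2}\big[\zeta_0(lk)-\zeta_0(2lk)\big].
\]
On the support of the piece at scale $l$, we have $l^2|F^\circ|\ge c$. By \eqref{eq:scaled}, also $l^2|F|\ge c/2$ there, if $l_1$ is large and $\eta_0$ is small. Write
\[
\hat G-\frac1{F^\circ}=\frac{N-1}F+\frac{F^\circ-F}{FF^\circ}.
\]
By Lemma~\ref{lem:wiener} and \eqref{eq:scaled}, this piece contributes $O(l^{2-d}(\eta+l^{-\kappa})\jb{x/l}^{-2\rho})$ to the inverse transform. Since $2\rho-d+2-\kappa>4$, the sum over $l\le l_2$ is
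\[
\lesssim|x|^{2-d}(\eta+|x|^{-\kappa})(1+|M||x|^2)^{-2}.
\]
The remaining parts of $\hat G$ and $1/F^\circ$ contribute $O(|x|^{-2\rho})$, by \eqref{eq:nonres} and by integration by parts respectively. This is within the stated bound, because $M$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:llt}}
Take $\lambda=\eps\ee_D$ and $M=\mu_D\eps$ in Proposition~\ref{prop:gauss}, and let $\eps\downarrow0$. This gives (a) for some $\kappa>0$. In particular \eqref{H} holds with $\rho_0=d-2$. From now on we may therefore take $b$ as close to $2$ as we wish, and then any $\kappa<\min\{2,d-6\}$ is admissible. The constants $\mathbf c$ and $c_Y$ do not depend on $b$, since the limits in the theorem determine them.

For (b), we use
\[
\Pp(0\lra x,\ Y(0,x)=m)=\frac1{2\pi}\int_{-\pi}^\pi e^{-ism}\,G_{-is\ee_Y}(x)\,ds.
\]
For $Y=D$ in the nearest-neighbor model, $D(0,x)$ has the parity of $\|x\|_1$. The integral then equals $\varpi$ times the integral over $[-\pi/2,\pi/2]$.

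Fix a small $s_0>0$. By \eqref{eq:nonres}, the range $|s|\ge s_0$ contributes $O(|x|^{-2\rho})$. For $|s|<s_0$, apply Proposition~\ref{prop:gauss} with $M=-i\mu_Ys$. By \eqref{eq:taylor}, $\eta\lesssim|s|^{\kappa/2}$, so the integrated error is
\[
\lesssim|x|^{2-d}\int\frac{|s|^{\kappa/2}+|x|^{-\kappa}}{(1+|s||x|^2)^2}\,ds\lesssim|x|^{-d-\kappa}.
\]
Extending the integral of the main term to $\mathbb R$ costs less than any power of $|x|$. Finally,
\[
\frac1{2\pi}\int_{\mathbb R}e^{-ism}\psi_d(-ic_Y|x|^2s)\,ds=\frac1{c_Y|x|^2}f_d\Big(\frac m{c_Y|x|^2}\Big).
\]
Dividing by $\tau(x)$ proves (b).

For (c), note that $(k,-is\ee_R)$ is nonresonant whenever $s\ne0$. Let $\varphi$ be continuous and integrable, with compactly supported Fourier transform. The same computation gives, uniformly in $t$,
\[
|x|^2\,\E_x[\varphi(R-t)]=\frac1{c_R}f_d\Big(\frac t{c_R|x|^2}\Big)\int\varphi+o(1).
\]
The indicator of $[0,l]$ lies between two such functions whose integrals are arbitrarily close to $l$. This is the usual last step in a nonlattice local limit theorem \cite{Sto}, and (c) follows. \qed

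\section{Proof of Theorem \ref{thm:fluct}}\label{sec:fluct}
We fix $b$ close to $2$, set $k=0$, and write $F(\lambda)$, $h_\lambda$, $\cL_\lambda$ and so on.

We first show that $(\re F(\lambda))_-=o(|F(\lambda)|)$ as $\lambda\to0$. Suppose instead that $\re F(\lambda)\le-c|F(\lambda)|<0$ along a sequence, and put $\lambda'=\lambda-F(\lambda)\ee_D/\mu_D$. Then $\re\lambda'_D\gtrsim|F(\lambda)|$. Since $F$ is $C^1$, we also have $F(\lambda')=o(|F(\lambda)|)$. By \eqref{eq:chi}, $N(\lambda')=F(\lambda')\hat G(0,\lambda')\to0$, a contradiction.

We may therefore apply Proposition~\ref{prop:gauss} with $M=(\re F)_++i\operatorname{Im}F=(1+o(1))F(\lambda)$. As $\lambda\to0$ and $|x|\to\infty$, it gives
\begin{equation}\label{eq:master}
\E_x[e^{-\lambda\cdot S}]=\psi_d(M|x|^2/\sigma^2)+o(1),\qquad\big|\E_x[e^{-\lambda\cdot S}]\big|\lesssim(1+|F(\lambda)||x|^2)^{-2}.
\end{equation}
By continuity from $\Theta_+$, this also holds when $F(\lambda)=0$. For $s\in\mathbb R^2$, define $\lambda(s)$ by $-\lambda(s)\cdot S=is\cdot\Delta$. Note that $\mu\cdot\lambda(s)=0$.

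Our lower bounds on $|F|$ use the nonnegative function $\delta_\lambda=\cL|h_\lambda|-|\cL_\lambda h_\lambda|$. By \eqref{eq:inv} and \eqref{eq:h}, $\fm(\delta_\lambda)\le|F(\lambda)|\,\fm(|I_\lambda|)$. Lemma~\ref{lem:supp} then gives, for each fixed $\eta>0$,
\begin{equation}\label{eq:def}
|F(\lambda)|\gtrsim\inf\{\delta_\lambda(A):\dist(A,\Lambda)\le\eta\}.
\end{equation}
We also note that $h(A)>0$ whenever repeated straight steps from $A$ are possible and lead to states tending to $\Lambda$. This follows from $\cL h=h$ and $h(\Lambda)>0$.

\subsection{Dimensions above eight}
Here $q_*>2$, so $F$ has a second order expansion in $\lambda$. Thus $F(\lambda(s))=\frac12\Sigma(s)+o(|s|^2)$ for a real quadratic form $\Sigma$, which is nonnegative by the sign estimate above.

To see that $\Sigma$ is definite, take the vertex set $H=\{0,\ee_1\}+\{-\ee_2,0,\ee_2\}$, with $u=\ee_1$ and $v=2\ee_1$. Consider three open subgraphs on $H$: the outer hexagon, all seven nearest-neighbor edges, and these seven edges less $\{-\ee_2,\ee_1-\ee_2\}$. The values of $S(0,u)$ are
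\[
(0,3,3/2),\qquad(0,1,3/5),\qquad(0,1,3/4).
\]
For $A$ near $\Lambda$, these give three transitions of $\cL$ with weights bounded below. All three lead to the same state $A'=(A\cup H)-v$, and $|h_\lambda(A')|\ge c$ for small $\lambda$. The differences of their $(D,R)$ marks span $\mathbb R^2$, so two of their phases differ by an amount of order $|s|$. Hence $\delta_{\lambda(s)}(A)\gtrsim|s|^2$, and \eqref{eq:def} shows that $\Sigma$ is positive definite.

Now take $\lambda=s_0\ee_P/(c_P|x|^2)+\lambda(s)/|x|$, with $s_0\ge0$. By \eqref{eq:master},
\[
\E_x\exp\Big(-\frac{s_0P}{c_P|x|^2}+\frac{is\cdot\Delta}{|x|}\Big)\longrightarrow\psi_d\Big(s_0+\frac{\Sigma(s)}{2\sigma^2}\Big).
\]
The limit is the transform of $(T_d,\sqrt{T_d}Z)$, where $Z$ has covariance form $\Sigma/\sigma^2$. This proves (a).

\subsection{Dimensions seven and eight}
Let $\omega(\eps)=\eps^{1/2}$ for $d=7$, and $\omega(\eps)=\eps\log(1/\eps)$ for $d=8$.

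\begin{proposition}\label{prop:low}
For small $s$, we have $|F(\lambda(s))|\lesssim|s|\,\omega(|s|)$ and $|F(\lambda(s_1,0))|\gtrsim|s_1|\,\omega(|s_1|)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:fluct}(b) given Proposition \ref{prop:low}]
We have $\fw^{-1}\omega(\fw^{-1})\asymp|x|^{-2}$. By the upper bound and \eqref{eq:master},
\[
\lim_{s\to0}\limsup_{|x|\to\infty}\big|\E_xe^{is\cdot\Delta/\fw}-1\big|=0,
\]
which gives tightness. By the lower bound and \eqref{eq:master}, the characteristic function of any subsequential limit of $\Delta_1/\fw$ is $O((1+|s_1|)^{-3})$. It is therefore integrable, and the limit has a bounded density.
\end{proof}

\begin{proof}[Proof of the upper bound in Proposition \ref{prop:low}]
We now know that $\tau\lesssim g_0:=\jb\cdot^{2-d}$. Lemma~\ref{lem:diag}(ii), \eqref{eq:merge} and \eqref{eq:w} remain valid with $g_0$ and $2$ in place of $g$ and $b$. Let $\lambda=\lambda(s)$, $\eps=|s|$ and $\omega=\omega(\eps)$, and put
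\[
\phi(a)=\min\{\jb a^{2-d},\eps\jb a^{4-d}\},\qquad\Psi(A)=\sum_{a\in A}\phi(a).
\]
By rearrangement,
\begin{equation}\label{eq:phi}
\sup_y\,(g_0*g_0*\phi)(y)\lesssim\sum_a\min\{\jb a^{6-2d},\eps\jb a^{8-2d}\}\lesssim\omega.
\end{equation}

Multiplying \eqref{eq:second} by $F$ and using continuity gives
\[
(1-\cK_\lambda^1)h_\lambda=N(\lambda)+F(\lambda)J_\lambda+\cK_\lambda^0h_\lambda.
\]
The last term involves only the values $h_\lambda(A_j)=N_j(\lambda)$. The right side therefore differs from its value at $0$ by $O(\eps)$ in norm, and so
\begin{equation}\label{eq:hdiff}
(1-\cK_\lambda^1)(h_\lambda-h)=f+O(\eps),\qquad f:=(\cK_\lambda^1-\cK_0^1)h.
\end{equation}
Since $0\le h\le1$, Lemma~\ref{lem:diag}(ii) with $q=0,1$ and \eqref{eq:w} give
\[
|f(A)|\lesssim\sum_{a\in A}\sum_u\E[\min\{1,\eps\ell(0,u)\};\cE(0,a,u)]\lesssim\Psi(A).
\]
With $\gamma_0=(b-2)/2\in(0,1)$ we have $\phi\le\eps^{\gamma_0}g$. We record the consequence
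\begin{equation}\label{eq:holder}
\|h_\lambda-h\|\lesssim\eps^{\gamma_0}.
\end{equation}

Next, attach to a line $yy'$ of a diagram an extra line ending at $a'$, with weight $\phi(a'-u)$. By \eqref{eq:merge} and \eqref{eq:phi}, this costs a factor $\omega$:
\begin{equation}\label{eq:attach}
\sum_{t,a'}g_0(y-t)g_0(t-y')g_0(t-a')\phi(a'-u)\lesssim\omega\,g_0(y-y').
\end{equation}
Applied to the four lines of the diagram for $\cE(0,a,u)$, this gives $\|\cK_\lambda^1f\|\lesssim\omega$. By \eqref{eq:hdiff}, $h_\lambda-h=f+(1-\cK_\lambda^1)^{-1}(\cK_\lambda^1f+O(\eps))$. Hence $|h_\lambda-h|\lesssim\Psi+\omega V$.

We also have $\cL^{(D)}\Psi\lesssim\Psi+\omega$. A point $a\in A$ contributes $\lesssim\sum_u\jb u^{6-2d}\phi(a-u)\lesssim\phi(a)$, by \eqref{eq:conv}. A point of $\cC^A$ is attached to one of two disjoint paths from $0$ to $u$ off $A$, and the number of vertices of the other path bounds $D^A(0,u)+1$. By \eqref{eq:attach}, such points contribute $\lesssim\omega\sum_ug_0(u)(g_0*g_0)(u)\lesssim\omega$ in total.

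It follows that $\cL^{(D)}|h_\lambda-h|\lesssim\Psi+\omega V$. By \eqref{eq:U}, \eqref{eq:tree} and \eqref{eq:phi},
\[
\big|\fm\big((\cL-\cL_\lambda)(h_\lambda-h)\big)\big|\lesssim\eps\,\fm\big(\cL^{(D)}|h_\lambda-h|\big)\lesssim\eps\omega.
\]
Finally, the linear term of $\fm((\cL-\cL_\lambda)h)$ is $\mu\cdot\lambda=0$. Lemma~\ref{lem:diag}(ii) with $q=1,2$ gives
\[
\big|\fm((\cL-\cL_\lambda)h)\big|\lesssim\sum_u\E[\min\{\eps\ell(0,u),\eps^2\ell(0,u)^2\};0\Leftrightarrow u]\lesssim\eps\omega.
\]
The bound now follows from \eqref{eq:Fformula}.
\end{proof}

The lower bound comes from long loops.

\begin{lemma}\label{lem:loops}
There are $\eta,c,C>0$ such that the following holds for all large $l$ and all $A$ with $\dist(A,\Lambda)\le\eta$. The transitions of $\cL$ from $A$ that have $cl^2\le D^A(0,u)\le Cl^2$, and lead to a state $A'$ with $h(A')\ge c$ and $V(A')\le C$, have total weight at least $cl^{4-d}$.
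\end{lemma}
\begin{proof}
Let $\Lambda'=-\ee_1+\mathbb Z\ee_2$. Since $h(\Lambda')>0$, it suffices to produce states $A'$ in a fixed small neighborhood of $\Lambda'$. We choose $K$ large, then $\eta$ small, then $l$ large. Below, ``small'' means that the quantity can be made as small as we wish by these choices. In particular we may assume that $A$ and $\Lambda$ agree on $B(3K)$.

Write $V_x(A)=\sum_{a\in A}g(a-x)$. For $y\in2l\ee_1+B(l)$, put $x_\pm=\pm K\ee_2$ and $y_\pm=y+x_\pm$. The quantities $V_{x_\pm}(A)\lesssim K^{1-\rho}+K^\rho\eta$ are small. The average of $V_y(A)$ over $y$ is $O(\eta+l^{1-\rho})$. So $V_y(A)$ and $V_{y_\pm}(A)$ are small for at least half of the $y$. Fix such a $y$.

A simple open path from $x$ to $x+y$ passes through $a$ with probability $\lesssim\tau(y)[g(a-x)+g(a-x-y)]$. By Theorem~\ref{thm:llt}, there is therefore $C_1$ such that, for every set $E$,
\begin{equation}\label{eq:avoid}
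\Pp\big(D^E(x,x+y)\le C_1l^2\big)\ge\tau(y)\big[\tfrac34-CV_x(E)-CV_{x+y}(E)\big].
\end{equation}
Similarly, given $x\lra x+y$, the probability that $a\in\cC(x)$ is $\lesssim(g*g)(a-x)+(g*g)(a-x-y)$. Hence the conditional mean of $V_{x'}(\cC(x))$ is $O(K^{3b-d})$ whenever $x'$ is at distance at least $K$ from $x$ and $x+y$.

Let $\cC_\pm$ be the clusters of $x_\pm$ off $A$. By \eqref{eq:avoid} with $E=A$ and Markov's inequality, the following has probability at least $\tau(y)/2$: the cluster $\cC_+$ joins $x_+$ to $y_+$ in at most $C_1l^2$ steps, and $V_{x'}(\cC_+)$ is small for $x'=x_-,y_-,y$. Condition on such a $\cC_+$, and use \eqref{eq:avoid} with $E=A\cup\cC_+$. With conditional probability at least $\tau(y)/2$, the distinct cluster $\cC_-$ joins $x_-$ to $y_-$ in at most $C_1l^2$ steps, and $V_y(\cC_-)$ is small.

We discard the event that, in addition, one of $\cC_\pm$ contains a path of length at most $c_1l^2$ from $B(3K)$ to $B(y,3K)$. By the BK inequality and Theorem~\ref{thm:llt}, this has probability at most $\tau(y)^2/8$ if $c_1=c_1(K)$ is small enough. The remaining event has probability at least $\tau(y)^2/8$.

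On this event, the geodesic from $x_\pm$ to $y_\pm$ in $\cC_\pm$ contains a segment from $B(3K)$ to $B(y,3K)$ with no interior vertex in either box. Modify the configuration as follows.
\begin{itemize}
\item Close all edges touching the two boxes, except the end edges of these two segments.
\item Open all nearest-neighbor edges within $B(3K)\setminus\Lambda$.
\item In $B(y,3K)$, open a $2$-edge-connected graph with $O(K)$ vertices which contains the ends of both segments and meets $B(y,K)$ exactly in $\{y+j\ee_2:|j|\le K\}$.
\end{itemize}
With $u=y$ and $v=y+\ee_1$, we now have $0\Leftrightarrow u$ off $A$ and $c_1l^2\le D^A(0,u)\le C_1l^2+O(K)$. The distance from the new state to $\Lambda'$ is
\[
\lesssim V_y(A)+V_y(\cC_+)+V_y(\cC_-)+K^{1-\rho}+K^dl^{-\rho},
\]
which is small. The modification costs a factor depending only on $K$. Summing $\tau(y)^2\asymp l^{4-2d}$ over the admissible $y$ proves the lemma.
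\end{proof}

\begin{proof}[Proof of the lower bound in Proposition \ref{prop:low}]
Let $\lambda=\lambda(s_1,0)$ and $\eps=|s_1|$, and let $A$ be near $\Lambda$. By \eqref{eq:holder} and Lemma~\ref{lem:ops}, the argument $\vartheta$ of $\cL_\lambda h_\lambda(A)$ is $O(\eps^{\gamma_0})$. Summing over the transitions of $\cL$ from $A$, with marks $m$ and target states $A'$,
\[
\delta_\lambda(A)=\sum\text{weight}\cdot|h_\lambda(A')|\,\Big[1-\cos\big(\arg(e^{-\lambda\cdot m}h_\lambda(A'))-\vartheta\big)\Big].
\]
For the transitions in Lemma~\ref{lem:loops}, \eqref{eq:holder} shows that the angle is $s_1D^A(0,u)+O(\eps^{\gamma_0})$. If $\eps^{\gamma_0/2}\le\eps l^2\le c'$ for a small constant $c'$, these transitions contribute at least a constant times
\[
(\eps l^2)^2\,l^{4-d}=\eps^2l^{8-d}.
\]
For $d=7$, the largest such $l$ gives $\eps^{3/2}$. For $d=8$, sum over a geometric sequence of values of $l$, with ratio large enough that the ranges of $D^A(0,u)$ are disjoint. This gives $\eps^2\log(1/\eps)$. The bound follows from \eqref{eq:def}.
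\end{proof}

\section{Proof of Corollary \ref{cor:sphere}}\label{sec:cor}
Let $a_m$ be the expectation in the corollary, with $a_{-1}=0$. For complex $0<|z|<1$, we have $\sum_ma_mz^m=\hat G(0,-\log z\,\ee_D)$. At these parameters, each element of $\cB$ is a power series $\sum_m\alpha_mz^m$ with $\sum_m(1+m)|\alpha_m|<\infty$. As $F$ vanishes at $z=1$, the function $F/(1-z)$ has summable coefficients, and its value at $z=1$ is $\mu_D$. Every other point of the unit circle is nonresonant, because $k=0$.

By Theorem~\ref{thm:decon}, the function $(1-z)\sum_ma_mz^m$ therefore extends continuously to the closed disc. Near each point of the circle it is a ratio of absolutely convergent series with nonvanishing denominator. By Wiener's theorem in its local form, its Fourier coefficients $a_m-a_{m-1}$ are absolutely summable. Their sum is the value at $z=1$. Hence $a_m\to1/\mu_D=\mathbf c/(z_dc_D)$. \qed

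\end{document}
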